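\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\m}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
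\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Stable recovery of the density and all twenty-one elastic moduli of weakly anisotropic or weakly heterogeneous media from scattered elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dynamic Dirichlet-to-Neumann map determines the density and the full stiffness tensor of a smooth, weakly anisotropic body, with H\"older stability. The underlying isotropic medium is unknown, may be strongly heterogeneous, and is subject only to a non-trapping condition. The same conclusion holds near every homogeneous medium, however anisotropic. No symmetry class, analyticity or genericity is assumed, and the two shear wave speeds may coincide on an arbitrary set. We also show that the linearized problem for all twenty-two coefficients is injective at every smooth isotropic medium.
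\end{abstract}

\section{Introduction}

This paper asks whether the density and the anisotropic stiffness tensor of a heterogeneous body can be recovered stably from the waves it scatters back to its surface. Most rocks are only weakly anisotropic \cite{Thomsen}, so seismologists linearize about an isotropic model and infer the moduli from the angular dependence of scattered amplitudes. We prove uniqueness and stability for the nonlinear problem in this regime.

Our starting point is the work of Bhattacharyya, de Hoop, Katsnelson and Uhlmann \cite{BHKU1}. They show that the reflection operator at a curved interface determines the Taylor series of the isotropic wave speeds and density just below it. They name recovery in the interior as their main motivation, and they leave anisotropy for later. We address both questions. Our domain $\Omega$ plays the part of the region below the interface. The data is its Dirichlet-to-Neumann map, through which that region enters the transmission conditions.

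For isotropic media, interior uniqueness was first obtained under simplicity or convex foliation assumptions \cite{Rach1,Rach2,SUV,BHKU2}. The static problem was recently solved without restrictions by OpenAI \cite{OpenAI} and by Diao and Durdiev \cite{DD}, with logarithmic stability in \cite{DDstab}. Dynamic uniqueness without geometric assumptions followed in \cite{DDDZ}. For scalar waves, stability has been derived from travel times and ray transforms, under assumptions on conjugate points or convexity \cite{SU05,BZ,SUV16}.

Much less is known for general anisotropy. Piecewise homogeneous media are treated in \cite{HNZ,CNO}, and generic media are determined at the boundary in \cite{ISSW}. The closest work to ours is that of Lassas, Ma, Oksanen, Salo and Zhai \cite{LMOSZ}, who study anisotropic perturbations in the problem linearized at a homogeneous isotropic medium, and use linear estimates to obtain local rigidity. The microlocal theory of linearized inversion \cite{Beylkin,NolanSymes,Stolk}, extended to anisotropic elasticity by Stolk and de Hoop \cite{SdH}, recovers the singularities of a perturbation of a known background. It requires conditions that control imaging artifacts, and it avoids points where the multiplicity of a wave speed changes. We know of no published uniqueness or stability theorem for an open set of smooth, fully anisotropic media.

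A simple example shows where the information lies. In a homogeneous medium, take two plane waves with frequency $\omega$, wave vectors $\xi_1,\xi_2$ and polarizations $V_1,V_2$. To first order, a perturbation $(q_\rho,q_C)e^{i(\xi_2-\xi_1)\cdot x}$ of the density and stiffness scatters one wave into the other with amplitude
\begin{equation}\label{amp}
\omega^2q_\rho\,V_1\cdot V_2-q_C(V_1\odot\xi_1,\,V_2\odot\xi_2),
\end{equation}
where $\odot$ is the symmetrized tensor product. One hopes to find $q_\rho$ and $q_C$ by varying the angles and modes while $\xi_2-\xi_1$ stays fixed.

Three difficulties stand between this formula and a theorem. First, an estimate for the derivative at one medium only distinguishes that medium from its neighbours \cite{SU09}. To compare two unknown media we must propagate waves in both, and near isotropy the two shear modes cannot be separated. We keep them together and estimate only the total scattered energy. Second, the incident and scattered rays may meet again and produce an artifact. We observe that for backscattering every artifact comes from a strictly lower spatial frequency, and this is enough in a Sobolev space of large negative order. Third, high frequency waves leave a finite-dimensional ambiguity. We remove it by showing that an invisible perturbation is a commutator with a differential operator, and that invariance under rigid motions forces this operator to vanish.

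\subsection{Basic notation and definitions}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. Let $\cQ$ be the $22$-dimensional space of pairs consisting of a real number and a real symmetric bilinear form on symmetric $3\times3$ matrices. A \emph{medium} is a function $\m=(\rho,C)\in C^\infty(\Ob;\cQ)$ with $\rho>0$ and $C$ positive definite. Write $\eps(u)=\frac12(\nabla u+\nabla u^T)$ and $Lu=\dv(C\eps(u))$. For $f\in C_c^\infty(\R\times\p\Omega;\CC^3)$ let $u^f$ solve
\begin{equation}\label{ibvp}
\rho\,\p_t^2u=Lu\ \text{ in }\R\times\Omega,\qquad u=f\ \text{ on }\R\times\p\Omega,\qquad u=0\ \text{ for }t\ll0 .
\end{equation}
The Dirichlet-to-Neumann map $\Lambda$ sends $f$ to the boundary traction of $u^f$. Fix any integer $m\ge1$ and put
\[
\|\Lambda_1-\Lambda_2\|_{m,T}=\sup\big\{|\langle(\Lambda_1-\Lambda_2)f,g\rangle| : f,g\in C_c^\infty((0,T)\times\p\Omega),\ \|f\|_{H^m},\|g\|_{H^m}\le1\big\}.
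\]
This norm becomes weaker as $m$ grows. We write $H^{-s}(\Omega)$ for the space of restrictions to $\Omega$ of elements of $H^{-s}(\R^3)$. A distribution supported in $\Ob$ acts on $C^\infty(\Ob)$ through any smooth extension.

The Christoffel matrix $G(x,\xi)$ is defined by $W\cdot GV=\rho^{-1}C(W\odot\xi,V\odot\xi)$. A medium is isotropic if $C\eps=\lambda(\tr\eps)I+2\mu\eps$. Its wave speeds are then $c_P=\sqrt{(\lambda+2\mu)/\rho}$ and $c_S=\sqrt{\mu/\rho}$, with $c_P>c_S$. The $P$ and $S$ rays are the geodesics of $c_P^{-2}dx^2$ and $c_S^{-2}dx^2$.

\begin{definition}\label{def:nt}
An isotropic medium is \emph{non-trapping} if
\begin{enumerate}
\item[(i)] no $P$ ray or $S$ ray stays in $\Ob$ for all time, and
\item[(ii)] no closed curve in $\Ob$ with continuous unit tangent consists of one arc of a $P$ ray and one arc of an $S$ ray.
\end{enumerate}
\end{definition}

If $c_P/c_S$ is constant, (ii) follows from (i). Both conditions hold if some $\varphi\in C^\infty(\Ob)$ has positive definite Hessian on $\ker d\varphi$ in both metrics. To see this, maximize $\varphi$ over the closed curve, or over the closure of the trapped ray. In particular, the Herglotz condition $x\cdot\nabla c<c$ for both speeds is sufficient. The definition places no restriction on conjugate points, and $\p\Omega$ need not be convex.

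\subsection{Statement of the theorems}

\begin{theorem}[Weak anisotropy]\label{thm:main}
Let $\cM$ be a set of non-trapping isotropic media which is compact in $C^\infty(\Ob)$. There are integers $s,k$ and numbers $T,\epsilon,C_0>0$ such that any two media $\m_1,\m_2$ at $C^k(\Ob)$-distance less than $\epsilon$ from $\cM$ satisfy
\begin{equation}\label{lip}
\|\m_1-\m_2\|_{H^{-s}(\Omega)}\le C_0\|\Lambda_1-\Lambda_2\|_{m,T}.
\end{equation}
\end{theorem}

\begin{theorem}[Weak heterogeneity]\label{thm:hom}
The same conclusion holds, with $s=2m+2$, if $\cM$ consists of a single homogeneous medium with an arbitrary positive definite stiffness tensor.
\end{theorem}

Interpolation of Sobolev norms on $\Omega$ gives the following consequence.

\begin{cor}
In both theorems, $\Lambda_1=\Lambda_2$ on $(0,T)$ implies $\rho_1=\rho_2$ and $C_1=C_2$ on $\Ob$. For every $l\ge0$ and $0<\vartheta<1$ there are $l'$ and $C'$ such that
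\[
\|\m_1-\m_2\|_{C^l(\Ob)}\le C'\,\|\m_1-\m_2\|_{C^{l'}(\Ob)}^{1-\vartheta}\,\|\Lambda_1-\Lambda_2\|_{m,T}^{\vartheta}.
\]
\end{cor}

The next theorem says that the derivative of $\m\mapsto\Lambda$, written after a Laplace transform in time, is injective at every isotropic medium. It needs no assumption on the rays.

\begin{theorem}\label{thm:lin}
Let $\m_0=(\rho,C)$ be isotropic, and let $q=(q_\rho,q_C)$ be a $\cQ$-valued distribution supported in $\Ob$. Suppose that
\begin{equation}\label{linzero}
\sigma\langle q_\rho,u\cdot v\rangle+\langle q_C,\eps(u)\otimes\eps(v)\rangle=0
\end{equation}
for all $\sigma>0$ and all $u,v\in C^\infty(\Ob)$ with $Lu=\sigma\rho u$ and $Lv=\sigma\rho v$. Then $q=0$.
\end{theorem}

\begin{rem}
Both media in \eqref{lip} are unknown and fully anisotropic. They need not agree on $\p\Omega$, and in Theorem \ref{thm:main} they need not be close to each other. On the other hand, $T$, $k$ and $\epsilon$ come from a compactness argument and are not explicit. We do not treat interfaces inside $\Omega$, or media that are both strongly anisotropic and strongly heterogeneous.
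\end{rem}

Theorems \ref{thm:lin}, \ref{thm:main} and \ref{thm:hom} are proved in Sections \ref{s:lin}, \ref{s:main} and \ref{s:hom}, respectively. Two lemmas of a standard nature are proved in Appendix \ref{app}. Throughout, the reference medium $\m_0$ is extended to $\R^3$ so that it remains isotropic, or homogeneous, and is constant outside a compact set.

\section{The linearized problem and proof of Theorem \ref{thm:lin}}\label{s:lin}

\subsubsection*{Summary of the proof}
We pass to a system with scalar principal part and test \eqref{linzero} with exponentially growing solutions. An induction on the order shows that the perturbation is a commutator $[\rho^{-1}L,X]$ with a differential operator $X$. We then prove that $X=0$. The use of holomorphic dependence on a complex null direction goes back to Eskin \cite{Eskin}, and it is central to \cite{OpenAI,DD}.

In this section $B$ is an open ball containing $\Ob$, pairings are bilinear, and ${}^T$ denotes the formal transpose.

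\subsection{Reduction to a system of Laplace type}

An operator is of \emph{Laplace type} if it has the form $\cP=\Delta+\sum_{k=1}^3A_k\p_k+A_0$ with smooth square matrices $A_k$ on $\R^3$. Put $A(\theta)=\sum_kA_k\theta_k$. We call $\theta\in\CC^3\setminus0$ \emph{null} if $\theta\cdot\theta=0$. For such $\theta$, the operator $\theta\cdot\nabla$ is a Cauchy--Riemann operator. We use the following known fact \cite{Eskin,NU}: for $x$ in any given ball and null $\theta$ near any given null vector, the equation
\begin{equation}\label{frame}
2\theta\cdot\nabla\Phi+A(\theta)\Phi=0
\end{equation}
has an invertible matrix solution which is smooth in $(x,\theta)$.

\begin{lemma}\label{l:cgo}
Let $\cP$ be of Laplace type.
\begin{enumerate}
\item[(a)] $\cP$ is injective on compactly supported distributions and maps $C^\infty(\overline B)$ onto itself.
\item[(b)] If $\theta$ is null and $a$ is a smooth solution of $2\theta\cdot\nabla a+A(\theta)a=0$ near $\overline B$, then for large $\tau$ there are solutions $e^{\tau\theta\cdot x}a_\tau$ of $\cP Z=0$ with $a_\tau\to a$ in $C^M(\overline B)$, for any prescribed $M$.
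\end{enumerate}
\end{lemma}

Let $L_\sigma=L-\sigma\rho$ and $b=\nabla\log\mu$. As in \cite{AITY}, we treat the divergence of $u$ as a fourth unknown. Set
\[
\cJ u=(u,\dv u),\qquad \cK F=\Big(\frac F\mu,\ \frac{\dv F-2b\cdot F}{\lambda+2\mu}\Big).
\]
With $d=\dv u$ we have
\begin{align*}
Lu&=\mu\Delta u+(\lambda+\mu)\nabla d+d\,\nabla\lambda+2\eps(u)\nabla\mu,\\
\dv Lu&=(\lambda+2\mu)\Delta d+2\nabla\mu\cdot\Delta u+2\nabla(\lambda+\mu)\cdot\nabla d+d\,\Delta\lambda+2\nabla^2\mu:\nabla u .
\end{align*}
The term containing $\Delta u$ cancels in $\dv Lu-2b\cdot Lu$. Regarding $u$ and $d$ as independent in these formulas, we obtain a $4\times4$ operator $\cP$ of Laplace type with
\begin{equation}\label{inter}
\cP\cJ=\cK L_\sigma,\qquad \cJ^T\cP^T=L_\sigma\cK^T .
\end{equation}
The parameter $\sigma$ enters $\cP$ linearly, and only in $A_0$. By Lemma \ref{l:cgo}(a), $L_\sigma$ is injective on compactly supported distributions for every real $\sigma$.

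Next put $\cR(u,d)=d-\dv u$ and $\cN(F,F')=\dv(\mu F)-2\mu b\cdot F-(\lambda+2\mu)F'$. Then $\cN\cK=0$. Since $(u,d)=\cJ u+(0,\cR(u,d))$, it follows that
\begin{equation}\label{constraint}
\cN\cP=\cD\cR,\qquad\text{where }\cD g=\cN\cP(0,g).
\end{equation}
The scalar operator $\cD$ has principal part $(\lambda+\mu)\Delta-(\lambda+2\mu)\Delta=-\mu\Delta$. Thus Lemma \ref{l:cgo} applies to $\cD$ and $\cD^T$ after division by $-\mu$.

\subsection{Invisible perturbations are commutators}

Let $\mathfrak D$ be the class of matrix differential operators whose coefficients are polynomials in $\sigma$ with values in $\mathcal E'(B)$.

\begin{lemma}\label{l:division}
Let $D\in\mathfrak D$. Suppose $\langle DZ,Z'\rangle=0$ for all $\sigma>0$ and all smooth solutions of $\cP^TZ=\cP^TZ'=0$ in $B$. Then $D=\cP X+X'\cP^T$ for some $X,X'\in\mathfrak D$.
\end{lemma}

\begin{proof}
We use induction on the order $r$ of $D$. Let $D_r(\theta)$ be its part of order $r$ with $\p$ replaced by $\theta$. If $\Phi$ solves \eqref{frame}, then $\Phi^{-T}$ solves the transport equation for $\cP^T$, for both $\theta$ and $-\theta$. So does $e^{\zeta\cdot x}\Phi^{-T}$ when $\zeta\cdot\theta=0$. Insert the solutions of Lemma \ref{l:cgo}(b) with phases $\pm\tau\theta\cdot x$, divide by $\tau^r$ and let $\tau\to\infty$. This gives
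\[
\langle\Phi^{-1}D_r(\theta)\Phi^{-T},e^{\zeta\cdot x}\rangle=0\qquad\text{for }\zeta\in\CC^3,\ \zeta\cdot\theta=0 .
\]
Since $\Phi$ is independent of $\sigma$, we may treat each power of $\sigma$ separately. By \cite[Theorem 7.3.2]{Hor}, $\Phi^{-1}D_r(\theta)\Phi^{-T}=2\theta\cdot\nabla Y_0$ for a unique $Y_0\in\mathcal E'(B)$. Hence $Y=\Phi Y_0\Phi^T$ is the unique solution in $\mathcal E'(B)$ of
\begin{equation}\label{Yeq}
2\theta\cdot\nabla Y+A(\theta)Y+YA(\theta)^T=D_r(\theta).
\end{equation}
By uniqueness, $Y$ is independent of the choice of $\Phi$ and is homogeneous of degree $r-1$ in $\theta$. It is weakly smooth in $\theta$, because $Y_0$ is obtained by convolution with the Cauchy kernel in the plane spanned by $\operatorname{Re}\theta$ and $\operatorname{Im}\theta$.

Parametrize the null vectors by $\theta(z)=(z_1^2-z_2^2,\,i(z_1^2+z_2^2),\,2z_1z_2)$, $z\in\CC^2\setminus0$. Then $\p_{\bar z_k}Y$ solves \eqref{Yeq} with zero right side, so it vanishes. By Hartogs' theorem $Y$ is entire in $z$, and it is homogeneous of degree $2r-2$.

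If $r=0$, this forces $Y=0$ and hence $D=0$. If $r\ge1$, then $Y$ is a homogeneous polynomial of degree $r-1$ in $z_1^2,z_1z_2,z_2^2$, which are linear functions of $\theta$. So $Y$ agrees on null vectors with the symbol of some $X\in\mathfrak D$ of order $r-1$. By \eqref{Yeq}, the operator $D-(\cP X-X\cP^T)$ has order at most $r$, and its symbol of order $r$ vanishes on null vectors. That symbol is therefore divisible by $\theta\cdot\theta$. Subtracting a suitable $X''\cP^T$ with $X''\in\mathfrak D$ leaves an operator of order $r-1$. It still satisfies the hypothesis, so the induction continues.
\end{proof}

Put $\cA=\rho^{-1}L$ and $L_qu=\dv(q_C\eps(u))$.

\begin{lemma}\label{l:comm}
Under the hypothesis of Theorem \ref{thm:lin}, there is a differential operator $X$ with coefficients in $\mathcal E'(B)$, independent of $\sigma$, such that
\begin{equation}\label{comm}
\rho\,[\cA,X]=L_q-q_\rho\cA .
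\end{equation}
\end{lemma}

\begin{proof}
Let $\dot L_\sigma=L_q-\sigma q_\rho$. By \eqref{inter}, $\cK^T$ maps solutions of $\cP^TZ=0$ to solutions of $L_\sigma u=0$. So \eqref{linzero} and Lemma \ref{l:division} give
\[
\cK\dot L_\sigma\cK^T=\cP\widetilde X+X'\cP^T,\qquad \widetilde X,X'\in\mathfrak D .
\]
This identity is polynomial in $\sigma$, so it holds for all real $\sigma$. Let $\cP^TZ=0$. Applying $\cN$ gives $\cD\cR\widetilde XZ=0$, and thus $\cR\widetilde XZ=0$ by compact support. Hence $\widetilde XZ=\cJ\widehat XZ$, where $\widehat X$ consists of the first three rows of $\widetilde X$. Since $\cK$ is injective,
\begin{equation}\label{hatX}
L_\sigma\widehat XZ=\dot L_\sigma\cK^TZ\qquad\text{whenever }\cP^TZ=0\text{ in }B .
\end{equation}

We now express $\widehat XZ$ in terms of $u=\cK^TZ$. If $\cD^Tg=0$, then $Z=\cN^Tg$ satisfies $\cP^TZ=0$ and $\cK^TZ=0$. By \eqref{hatX} and compact support, $\widehat X\cN^Tg=0$. Divide by $\cD^T$ to write $\widehat X\cN^T=W\cD^T+W'$, where $W,W'\in\mathfrak D$ and $W'$ has degree at most one in $\p_3$. Then $W'$ annihilates the solutions of $\cD^Tg=0$. By Lemma \ref{l:cgo}(b) its principal symbol vanishes on null vectors, which is impossible unless $W'=0$.

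Let $L_\sigma u=0$ near $\overline B$. We have $\cK^T(\mu u,0)=u$, so $\cP^T(\mu u,0)$ lies in the kernel of $\cJ^T$. It therefore equals $(\nabla g_0,g_0)=\cR^Tg_0$, where $g_0$ is a differential expression in $u$, polynomial in $\sigma$. Solve $\cD^Tg=-g_0$ and put $Z=(\mu u,0)+\cN^Tg$. By \eqref{constraint},
\[
\cP^TZ=0,\qquad \cK^TZ=u,\qquad \widehat XZ=\widehat X(\mu u,0)-Wg_0=:\sum_k\sigma^kX^{(k)}u .
\]
The last sum is finite. Set $X=\sum_kX^{(k)}\cA^k$. Since $\cA u=\sigma u$, equation \eqref{hatX} says that both sides of \eqref{comm} agree on $u$. This applies to every Dirichlet eigenfunction of $\cA$ in a larger ball. Expansions of test functions in these eigenfunctions converge in $C^\infty$, so \eqref{comm} follows.
\end{proof}

We will twice use the following elementary fact.
\begin{equation}\label{braid}
\text{A trilinear form that is symmetric in one pair of arguments and skew in another is zero.}
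\end{equation}
It implies that a stiffness perturbation is determined by the values $q_C(W\odot\xi,V\odot\xi)$. Indeed, if these vanish, then $q_{ijkl}$ is skew in $(j,l)$ and symmetric in $(i,j)$.

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Let $X$ be as in \eqref{comm}, of order $r$, with homogeneous symbols $X_r,X_{r-1},\dots$ obtained by replacing $\p$ with $\xi$. The symbol of $\cA$ is $G+G_1$, where $G_1$ is linear in $\xi$. Suppose $r\ge2$. The terms of orders $r+2$ and $r+1$ in \eqref{comm} give
\[
[G,X_r]=0,\qquad [G,X_{r-1}]+[G_1,X_r]+\p_\xi G\cdot\p_xX_r-\p_\xi X_r\cdot\p_xG=0 .
\]
Write $G=g\Pi+g'\Pi'$, where $\{g,g'\}=\{c_P^2|\xi|^2,c_S^2|\xi|^2\}$. The eigenprojections $\Pi,\Pi'$ depend only on $\xi$. The first equation gives $X_r=Y+Y'$ with $Y=\Pi X_r\Pi$ and $Y'=\Pi'X_r\Pi'$. Multiply the second equation by $\Pi$ on both sides. The terms containing $X_{r-1}$ and $Y'$ drop out, since $(\p_xY')\Pi=0$, $(\p_xG)\Pi=(\p_xg)\Pi$ and $\Pi(\p_\xi Y')\Pi=0$. Using $Y=\Pi Y\Pi$, we find that the derivative of $Y$ along the Hamilton field of $g$ is a linear function of $Y$ with smooth coefficients.

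Hence the support of $Y$ in $\R^3\times(\R^3\setminus0)$ is invariant under the geodesic flow. Because $Y$ is rational in $\xi$, this support has the form $F\times(\R^3\setminus0)$ with $F$ compact. Invariance makes $F$ open as well, so $F$ is empty. The same holds for $Y'$. Thus $X_r=0$, and $X$ has order at most one.

The terms of order three still give $[G,X_1]=0$. So $\xi$ is an eigenvector of $X_1(\xi)$ and of its transpose, with a common eigenvalue. As $X_1(\xi)\xi$ is a quadratic polynomial parallel to $\xi$, this eigenvalue is a linear form $v\cdot\xi$. The coefficient tensor of $X_1(\xi)-(v\cdot\xi)I$ is then totally skew. Therefore
\[
X=v\cdot\nabla+\beta\operatorname{curl}+X_0
\]
with compactly supported distributions $v,\beta,X_0$.

If $\eps(u)=0$, then \eqref{comm} gives $LXu=0$, so $Xu=0$. Constant $u$ give $X_0=0$. The rotations $u=w\times x$ give $w\times v+2\beta w=0$ for all $w$, so $\beta=0$ and $v=0$. Hence $X=0$ and $L_q=\gamma L$, where $\gamma=q_\rho/\rho$. Transposing gives $\gamma L=L\gamma$. Applied to a constant vector $w$, this yields $L(\gamma w)=0$, so $\gamma=0$. Finally $L_q=0$ implies $q_C=0$ by \eqref{braid}.
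\end{proof}

\section{Scattered waves and proof of Theorem \ref{thm:main}}\label{s:main}

\subsubsection*{Summary of the proof}
Suppose \eqref{lip} fails near $\m_0$ with $s=N+1$. By Theorem \ref{thm:lin} the failure occurs at high frequency. It is recorded by a nonzero measure on phase space that vanishes to order $2N$ at zero frequency. We compute the energy scattered from one mode into another in terms of this measure. Since the data are small, the energy backscattered at a point is bounded by the energy of its artifacts. This gives a doubling inequality for the measure with a constant independent of $N$, which is a contradiction for large $N$.

Until Section \ref{ss:recover}, $\m_0$ is either isotropic or homogeneous. We write $\Op$ for the semiclassical Weyl quantization and $S(1)$ for the symbols with all derivatives bounded; see \cite{Zworski} for the calculus and for defect measures. \emph{Negligible} means $O(h^M)$ for every $M$.

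\subsection{Reduction to high frequencies}

Let $u$ solve \eqref{ibvp} for $\m_1$. Let $v$ solve the wave equation for $\m_2$, with boundary value $g$ and with $v=0$ for $t\gg0$. Green's formula gives
\begin{equation}\label{green}
\langle(\Lambda_2-\Lambda_1)f,g\rangle=\int_\R\int_\Omega(\rho_1-\rho_2)\,\p_tu\cdot\p_tv-(C_1-C_2)(\eps(u),\eps(v))\,dx\,dt .
\end{equation}
For a function $q$ on $\R^3$ put $\|q\|_R=\|1_{\{|D|\le R\}}q\|_{L^2}$. In what follows, the media and the quantities $T,h,\gamma,q$ depend on an index $j\to\infty$, which we suppress.

\begin{definition}
Let $N\ge2m+1$. An \emph{$N$-sequence} at $\m_0$ consists of media $\m_1,\m_2\to\m_0$ in $C^\infty(\Ob)$ and positive numbers $T\to\infty$, $h\to0$ and $\gamma$, such that $q=\gamma(\m_1-\m_2)1_\Omega$ has the following properties.
\begin{enumerate}
\item[(i)] $\|q\|_{H^{-N-1}(\R^3)}$ is bounded, and so is $\|q\|_{R/h}$ for each $R>0$.
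\item[(ii)] $\gamma\|\Lambda_1-\Lambda_2\|_{m,T}=o(h^N)$.
\item[(iii)] $(\Op(n)q,q)_{L^2}\to\int\tr(n\,d\nu)$ for all matrix symbols $n\in C_c^\infty(\R^3_x\times\R^3_\eta)$, where $\nu$ is a locally finite measure with values in the nonnegative operators on $\cQ\otimes\CC$.
\end{enumerate}
\end{definition}

Given (i), property (iii) holds along a subsequence. The measure $\nu$ is supported in $\Ob\times\R^3$. Replacing $h$ by $h/R$ gives another $N$-sequence, whose measure is the image of $\nu$ under $\eta\mapsto\eta/R$.

\begin{lemma}\label{l:seq}
Let $N\ge2m+1$, and assume that \eqref{linzero} at $\m_0$ implies $q=0$. Suppose that \eqref{lip}, with $\cM=\{\m_0\}$ and $s=N+1$, fails for every choice of $k,T,\epsilon,C_0$. Then there is an $N$-sequence with
\begin{equation}\label{growth}
\nu\ne0,\qquad \tr\nu(\{|\eta|<R\})\le R^{2N}\quad\text{for all }R>0 .
\end{equation}
\end{lemma}

\begin{proof}
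Take counterexamples with $k=T=C_0=j$ and $\epsilon=1/j$. Choose $\gamma$ so that
\[
\sup_{R\ge1}R^{-N}\|q\|_R=1 .
\]
Then $q$ is bounded in $H^{-N-1}$, and therefore $\gamma\|\Lambda_1-\Lambda_2\|_{m,T}\to0$. Choose $R_j\ge1$ with $\|q\|_{R_j}\ge R_j^N/2$.

Suppose $R_j$ has a bounded subsequence. Along a further subsequence, $q$ converges in $H^{-N-2}$ to some $q^\infty\ne0$ supported in $\Ob$. For fixed boundary data, the solutions of \eqref{ibvp} converge smoothly on bounded time intervals to those for $\m_0$. Passing to the limit in \eqref{green}, we get for the medium $\m_0$ and every $t'$
\[
\int\langle q^\infty_\rho,\p_tu^f(t)\cdot(\p_tu^g)(t'-t)\rangle+\langle q^\infty_C,\eps(u^f(t))\otimes\eps(u^g(t'-t))\rangle\,dt=0 .
\]
All derivatives of $u^f$ and $u^g$ are bounded, by conservation of energy and elliptic regularity. Take $f$ and $g$ to be products of a nonnegative function of $t$ and an arbitrary smooth function on $\p\Omega$. Integrating against $e^{-\sqrt\sigma\,t'}$ gives \eqref{linzero} for $q^\infty$, which is a contradiction.

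So $h=1/R_j\to0$. Replace $\gamma$ by $h^N\gamma$. Then (i) and (ii) hold, $\|q\|_{1/h}\ge1/2$, and $\|q\|_{R/h}\le R^N$ for $R\ge h$. For $\beta\in C_c^\infty$, the function $\beta(hD)q$ is negligible outside any neighbourhood of $\Ob$, so no mass escapes in $x$. This proves \eqref{growth}.
\end{proof}

\subsection{Waves near a mode of the reference medium}\label{ss:waves}

Fix an $N$-sequence. Using a continuous extension operator, extend $\m_1$ and $\m_2$ separately to $\R^3$, so that they converge to $\m_0$ in $C^\infty$ and equal it outside a fixed compact set. The function $q$ is unchanged.

A \emph{mode} of $\m_0$ is a smooth eigenvalue $\omega(x,\xi)^2$ of its Christoffel matrix, of constant multiplicity, defined for $x\in\R^3$ and $\xi$ in an open cone. We take $\omega>0$ and write $\Pi$ for the eigenprojection. Vectors in the range of $\Pi$ are \emph{polarizations}. In the isotropic case the modes are $c_P|\xi|$ and $c_S|\xi|$. In the homogeneous case $\xi$ is constant along the Hamilton flow of $\omega$. In both cases the flow stays in the domain of the mode.

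A multiple eigenvalue may split in an arbitrary way when $\m_0$ is perturbed, so there is no geometric optics expansion. The following lemma replaces it. It is a form of microlocal finite propagation speed for symmetric systems, compare \cite{Ivrii}. Its point is that $\epsilon_0$ does not depend on $h$.

\begin{lemma}\label{l:tube}
Fix $r,T_0>0$ and a bounded subset of $S(1)$. There are $\epsilon_0>0$ and constants $C_M$ with the following property. Let $\omega,H',a,b$ belong to the bounded set, where $\omega$ is real and scalar with Hamilton flow $\Phi_t$, and $H'$ is a Hermitian matrix with $|\nabla H'|\le\epsilon_0$. If $|t|\le T_0$ and $\operatorname{dist}(\supp b,\Phi_t(\supp a))\ge r$, then
\[
\big\|\Op(b)\,e^{-it\Op(\omega I+H')/h}\Op(a)\big\|_{L^2\to L^2}\le C_Mh^M\qquad\text{for }0<h\le1 .
\]
\end{lemma}

For $i=1,2$ fix a mode $\omega_i$ and a compact arc of a trajectory $(x_i(t),\xi_i(t))$ of its Hamilton flow, with $t=0$ in its interior. Let $\zeta_i$ be a real, compactly supported cutoff in the domain of the mode, equal to one near the arc. Let $g_i$ be the Weyl symbol of $-h^2\rho_i^{-1/2}L_i\rho_i^{-1/2}$. Its principal part is the Christoffel matrix of $\m_i$.

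Near $\supp\zeta_i$, the eigenvalues of this matrix that converge to $\omega_i^2$ are uniformly separated from the others. The Riesz integral of the formal resolvent around this group is a formal symbol $\pi_i$ with
\[
\pi_i\#\pi_i=\pi_i=\pi_i^*,\qquad g_i\#\pi_i=\pi_i\#g_i ,
\]
where $\#$ is the Weyl product; see \cite{EW,NS}. The formal symbol
\[
\pi_i\#g_i\#\pi_i+(1-\pi_i)\#\omega_i^2\#(1-\pi_i)
\]
is Hermitian, and its principal part tends to $\omega_i^2I$. It has a Hermitian formal square root $H_i$ with positive principal part, whose lower order terms are found recursively from Sylvester equations. By construction,
\begin{equation}\label{intertw}
g_i\#\pi_i=\pi_i\#H_i\#H_i .
\end{equation}
Every term in these series is bounded in $C^\infty$ along the sequence. We sum the series, multiply by $\zeta_i$, and keep the names $\pi_i$ and $H_i$. Then $\pi_i\to\zeta_i\Pi_i$ and $H_i\to\zeta_i\omega_iI$ in $C^\infty$, and \eqref{intertw} holds near the arc up to a negligible error.

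Let $U_i(t)=e^{-it\Op(H_i)/h}$. This is a unitary group, and Lemma \ref{l:tube} applies to it for large $j$. Let $a_i$ be a scalar symbol supported sufficiently near $(x_i(0),\xi_i(0))$, and let $\|w_i\|_{L^2}\le1$. By \eqref{intertw} and the lemma,
\begin{equation}\label{wave}
u_i(t)=h\rho_i^{-1/2}\Op(\pi_i)U_i(t)\Op(a_i)w_i
\end{equation}
solves the wave equation for $\m_i$ during the time interval of the arc, up to an error that is negligible with all derivatives. Its velocity and strain are
\[
(\p_tu_i,\eps(u_i))=E_iU_i(t)\Op(a_i)w_i .
\]
Here $E_i$ is a semiclassical operator with compactly supported symbol, up to a negligible error. The symbol converges in $C^\infty$, and near the arc its limit is
\[
E_i^0(x,\xi)w=\sqrt{-1}\,\rho^{-1/2}\big(-\omega_i\Pi_iw,\ \Pi_iw\odot\xi\big).
\]

\subsection{The energy scattered between two modes}

We let $q$ act on pairs of a velocity and a strain as the matrix $\operatorname{diag}(q_\rho I,-q_C)$. When $\omega_1=\omega_2$, the entries of $(E_2^0)^*qE_1^0$ are then the amplitudes \eqref{amp}, divided by $\rho$.

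Choose $\beta\in C_c^\infty(\R^3)$ equal to one on a ball that contains all differences of frequencies from $\supp\zeta_1$ and $\supp\zeta_2$ in its interior. Put $q^\flat=\beta(hD)q$, which is bounded in $L^2$, and set
\[
Z=E_2^*q^\flat E_1,\qquad Z_a=\Op(a_2)Z\Op(a_1),\qquad \alpha_tX=U_2(-t)XU_1(t).
\]
Here $a=(a_1,a_2)$ is a pair of smooth, compactly supported scalar cutoffs with values in $[0,1]$. The operator $Z$ differs negligibly from $E_2^*qE_1$. Both $E_2^*$ and $q^\flat E_1$ have Hilbert--Schmidt norm $O(h^{-3/2})$, so $Z$ has trace norm $O(h^{-3})$. The group $\alpha_t$ is unitary for the Hilbert--Schmidt product $(X,Y)=\tr XY^*$.

Suppose $\nabla_\xi\omega_1$ and $\nabla_\xi\omega_2$ take disjoint sets of values on $\supp a_1$ and $\supp a_2$. Define a smooth, compactly supported, nonnegative symbol $n_a$ by
\begin{equation}\label{nsym}
\begin{split}
(n_a(x,\eta)q,q)=\frac1{4\pi^2}\int&\delta\big(\omega_1(x,\xi)-\omega_2(x,\xi+\eta)\big)\,a_1(x,\xi)\,a_2(x,\xi+\eta)\\
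&\times\big|E_2^0(x,\xi+\eta)^*\,q\,E_1^0(x,\xi)\big|^2\,d\xi,\qquad q\in\cQ\otimes\CC,
\end{split}
\end{equation}
where $|\cdot|$ is the Frobenius norm. Put $\cI(a)=\int\tr(n_a\,d\nu)$. The symbol $n_a$ is that of the normal operator of linearized inversion \cite{Beylkin,SdH}. The next lemma shows that it still governs the scattered energy when the modes split.

\begin{lemma}\label{l:energy}
Suppose $x_1(t_0)=x_2(t_0)$ and the velocities $v_i=\dot x_i(t_0)$ are different. There are neighbourhoods $W_i$ of $(x_i(t_0),\xi_i(t_0))$ and $t_*>0$, independent of the sequence, such that for $\supp a_i\subset W_i$ and $\chi\in C_c(-t_*,t_*)$,
\[
h^2\int\chi(t)(\alpha_tZ,Z_a)\,dt\to\chi(0)\cI(a),\qquad
h^2\int\chi(t)(\alpha_tZ_a,Z_a)\,dt\to\chi(0)\cI(a_1^2,a_2^2).
\]
\end{lemma}

\begin{proof}
Choose $r>0$ so small that no $(t,z)\ne0$ satisfies $|z-tv_i|<2r(|t|+|z|)$ for both $i=1$ and $i=2$. Choose $W_i$ and $t_*$ so that trajectories from $W_i$ stay in $\{\zeta_i=1\}$ and have velocity within $r$ of $v_i$ for $|t|\le t_*$.

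Both inner products in the lemma have the form
\begin{equation}\label{trace}
\iint\tr\big(K_2(t,x,y)^*q^\flat(x)K_1(t,x,y)q^\flat(y)^*\big)\,dx\,dy .
\end{equation}
Here $K_i$ is the kernel of $B_iU_i(t)B_i'$, where $B_i'=\Op(a_i)E_i^*$, and $B_i$ is $E_i$ in the first case and $E_i\Op(a_i)$ in the second. Thus $K_i(t,x,y)$ is obtained by applying $U_i(t)$ to the kernel $B_i'(\cdot,y)$ and integrating against $B_i(x,\cdot)$. Up to a negligible error, $B_i'(\cdot,y)=h^{-3}F((\cdot-y)/h)$, where $F$ is bounded in the Schwartz class and $\widehat F$ is supported in $\Sigma=\{\xi:(y,\xi)\in\supp a_i\}$. The function $B_i(x,\cdot)$ is a similarly rescaled Schwartz function centred at $x$. Both have $L^2$ norm $O(h^{-3/2})$, so $K_i=O(h^{-3})$.

Put $\ell=|t|+|x-y|$. We claim that
\begin{equation}\label{cone}
|K_i(t,x,y)|\le C_Mh^{-3}(1+\ell/h)^{-M}\qquad\text{if }|x-y-tv_i|\ge2r\ell,\quad |t|\le t_* .
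\end{equation}
This is clear for $\ell\le h$. It is also clear when $\ell$ exceeds a large constant, since $x$ or $y$ is then at distance at least $\ell/4$ from the spatial supports of the symbols.

In the remaining range, use the coordinate $x'=(\cdot-y)/\ell$ and the semiclassical parameter $h'=h/\ell$. Then $U_i(t)$ becomes the propagator at time $t/\ell$ of the symbol $H_i(y+\ell x',\xi)$. These symbols satisfy the hypotheses of Lemma \ref{l:tube} uniformly in $y$ and $\ell$. Up to a relative error $O(h'^M)$, the first of our two functions is microlocalized in an arbitrarily small fixed neighbourhood of $\{0\}\times\Sigma$, and the second is localized near $x'=(x-y)/\ell$. At time $t/\ell$ the rescaled flow carries $\{0\}\times\Sigma$ into $\{|x'-tv_i/\ell|\le r\}$. This set is at distance at least $r$ from $(x-y)/\ell$, so Lemma \ref{l:tube} proves \eqref{cone}.

By the choice of $r$, the bound \eqref{cone} applies at each point to at least one of the kernels. Hence
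\begin{equation}\label{product}
|K_1||K_2|\le C_Mh^{-6}(1+\ell/h)^{-M}\qquad\text{for }|t|\le t_* .
\end{equation}

Now rescale by $h$. The generator $\Op(H_i)$ becomes the quantization, with parameter one, of $H_i(y+hz,\xi)$. These operators are uniformly bounded and converge strongly to the multiplier $(\zeta_i\omega_i)(y,D_z)$. This remains true if $y$ varies along a convergent sequence. Their exponentials converge strongly as well. Therefore
\[
h^3K_i(h\tau,y+hz,y)\to(2\pi)^{-3}\int e^{\sqrt{-1}(z\cdot\xi-\tau\omega_i(y,\xi))}\,\big(a_iE_i^0(E_i^0)^*\big)(y,\xi)\,d\xi ,
\]
uniformly in $y$ and locally uniformly in $(\tau,z)$. In the second case $a_i^2$ replaces $a_i$.

By \eqref{product} and Schur's test, we may insert these limits in \eqref{trace}. After integration against $h^2\chi(t)\,dt$, the error is $o(1)\|q^\flat\|_{L^2}^2$. The integral in $\tau$ makes the two frequencies equal, and the Fourier transform in $z$ makes the two wave vectors differ by $\eta$. The result is $\chi(0)(n_a(x,hD)q^\flat,q^\flat)+o(1)$, with the squared cutoffs in the second case. This has the stated limit.
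\end{proof}

For real even $\chi\in C_c(-t_*/2,t_*/2)$, unitarity of $\alpha_t$ and the second limit, applied to $\chi*\chi$, give
\begin{equation}\label{kato}
\lim h^2\Big\|\int\chi(t)\,\alpha_tZ_a\,dt\Big\|_{HS}^2\le\|\chi\|_{L^2}^2\,\cI(a).
\end{equation}

We now use the smallness of the data.

\begin{prop}\label{p:ghost}
Let two trajectories start at the same point $x_1(0)=x_2(0)\in\Ob$. Let $I_i$ be the largest interval containing $0$ on which $x_i(t)\in\Ob$. Assume that $I_1$ and $I_2$ are compact, and that $\dot x_1(t)\ne\dot x_2(t)$ whenever $x_1(t)=x_2(t)$. Let $t_0=0,t_1,\dots,t_J$ be the times in $I_1\cap I_2$ at which $x_1=x_2$.

Then there are pairs of cutoffs $a^0,\dots,a^J$, with $a_i^l$ equal to one near $(x_i(t_l),\xi_i(t_l))$ and supported in any prescribed neighbourhood of that point, such that
\begin{equation}\label{ghost}
\cI(a^0)\le C_*\sum_{l=1}^J\cI(a^l).
\end{equation}
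The cutoffs and the constant $C_*$ are independent of $N$ and of the $N$-sequence.
\end{prop}

\begin{proof}
The meeting times are isolated because the velocities differ. By maximality of $I_i$, there are times just beyond each of its endpoints at which $x_i\notin\Ob$. So we can choose $\chi_i\in C_c^\infty(\R)$ equal to one near $I_i$, with $x_i\notin\Ob$ on $\supp\chi_i'$, and such that $\supp\chi_1\chi_2$ contains no further meeting times. Apply Section \ref{ss:waves} to arcs covering $\supp\chi_i$.

We choose the cutoffs in three steps. First, for $l\ge1$, fix $a^l$ with supports as in Lemma \ref{l:energy}. Second, choose real even $\theta,\psi\in C_c^\infty(\R)$ such that $\theta*\psi=1$ near $0$. Take their supports so small that Lemma \ref{l:energy} and \eqref{kato} apply at every $t_l$, and that the functions $\theta_l=(\theta*\psi)(\cdot-t_l)$ have disjoint supports in $\{\chi_1\chi_2=1\}$. For $l\ge1$ we also require that the trajectories lie in the interior of $\{a_i^l=1\}$ on $\supp\theta_l$.

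Third, choose $a=a^0$ with supports so small that the last property also holds for all trajectories from $\supp a_i$, and that these lie over the complement of $\Ob$ on $\supp\chi_i'$. We further require that the two families of trajectories have disjoint spatial projections at each time in the support of $\chi_1\chi_2-\sum_l\theta_l$.

Let $u_i$ be the waves \eqref{wave}. By Lemma \ref{l:tube}, $\chi_iu_i$ solves the wave equation in $\Ob$ up to a negligible error. So on bounded time intervals it differs negligibly, with all derivatives, from the exact solution with the same boundary value that vanishes in the past ($i=1$) or in the future ($i=2$). The boundary values have $H^m$ norm $O(h^{-m})$. Apply \eqref{green} to the first solution and the complex conjugate of the second. Since $q$ is bounded in $H^{-N-1}$ and $w_1,w_2$ are arbitrary, we obtain
\[
\Big\|\int\chi_1\chi_2\Op(a_2)(\alpha_tZ)\Op(a_1)\,dt\Big\|_{L^2\to L^2}=o(h^{N-2m}).
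\]
Put $F(t)=h^2(\alpha_tZ,Z_a)=h^2\tr\big(\Op(a_2)(\alpha_tZ)\Op(a_1)Z^*\big)$. The trace norm bound for $Z$ and $N\ge2m+1$ give $\int\chi_1\chi_2F\,dt\to0$. By \eqref{trace} and Lemma \ref{l:tube}, $F(t)$ is negligible when the two families of trajectories have disjoint projections. Hence
\begin{equation}\label{sumzero}
\sum_{l=0}^J\int\theta_lF\,dt\to0 .
\end{equation}

The term $l=0$ tends to $\cI(a^0)$ by Lemma \ref{l:energy}. For $l\ge1$ and $t\in\supp\theta_l$, Lemma \ref{l:tube} shows that $\alpha_{-t}Z_a$ changes negligibly when multiplied by $\Op(a_2^l)$ on the left and $\Op(a_1^l)$ on the right. So we may replace $Z$ by $Z_{a^l}$ in the first argument of $F(t)$, and
\[
\int\theta_lF\,dt=h^2\Big(\alpha_{t_l}\!\int\theta(t)\,\alpha_tZ_{a^l}\,dt,\ \int\psi(t)\,\alpha_tZ_{a^0}\,dt\Big)+o(1).
\]
By the Cauchy--Schwarz inequality and \eqref{kato}, the upper limit of the absolute value is at most $\|\theta\|_{L^2}\|\psi\|_{L^2}\,\cI(a^l)^{1/2}\cI(a^0)^{1/2}$. Inserting this in \eqref{sumzero} proves \eqref{ghost}.
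\end{proof}

\subsection{Recovery of the material parameters}\label{ss:recover}

Let $\m_0$ be isotropic. We use three pairs of modes in turn: $(S,S)$ at stage $p=1$, $(P,S)$ at stage $p=2$, and $(P,P)$ at stage $p=3$. They correspond to the subspaces
\[
\cQ_0=\cQ,\qquad \cQ_1=\{(0,\,I\otimes M+M\otimes I):M=M^T\},\qquad \cQ_2=\R\,(0,\,I\otimes I),\qquad \cQ_3=0 .
\]
For $\eta\ne0$, an \emph{$\eta$-pair} at $x$ is a pair of wave vectors with $\xi_2-\xi_1=\eta$ and $\omega_1(x,\xi_1)=\omega_2(x,\xi_2)$. Exactly one $\eta$-pair has $\xi_1$ and $\xi_2$ in opposite directions. We call it the \emph{backscattering pair}.

\begin{lemma}\label{l:algebra}
At stage $p$, the amplitudes \eqref{amp} vanish for all pairs if $q\in\cQ_p$. Conversely, if $q\in\cQ_{p-1}$ and the amplitudes vanish for all polarizations and all $\eta$-pairs near the backscattering pair, for one $\eta\ne0$, then $q\in\cQ_p$.
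\end{lemma}

\begin{proof}
The first statement holds because the strain of an $S$ wave is trace free.

\emph{Stage 1.} Let $n=-\eta/|\eta|$, and let $e,e',n$ be any orthonormal basis ending with $n$. We omit the sign $\odot$ and put $D=ee-nn$. The two wave vectors have directions $se\pm cn$, where $s=\sin\phi$, $c=\cos\phi$ and $\phi$ is small. For the polarizations $ce\mp sn$ the strains are $scD\pm(c^2-s^2)en$. For the polarization $e'$ they are $s\,ee'\pm c\,e'n$. Three choices of polarizations give
\begin{align*}
c_S^2q_\rho\cos2\phi-\tfrac14\sin^22\phi\;q_C(D,D)+\cos^22\phi\;q_C(en,en)&=0,\\
c_S^2q_\rho-s^2q_C(ee',ee')+c^2q_C(e'n,e'n)&=0,\\
q_C\big(scD+(c^2-s^2)en,\ s\,ee'-c\,e'n\big)&=0 .
\end{align*}
The first is a polynomial in $\cos2\phi$, so $q_\rho=q_C(D,D)=q_C(en,en)=0$. The second then gives $q_C(ee',ee')=0$. The third is a homogeneous cubic in $(s,c)$, and its coefficients give
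\[
q_C(en,e'n)=q_C(en,ee')=q_C(D,ee')=q_C(D,e'n)=0 .
\]
These relations hold for every choice of $e,e'$. Every trace free symmetric tensor on $n^\perp$ is a multiple of some $ee'$. So $q_C$ vanishes on the four-dimensional space spanned by the tensors $ee'$ and $en$. Modulo this space, $D$ equals $\frac12(I-3nn)$ for every $e$. The relations involving $D$ now show that $q_C$ vanishes on all pairs of trace free tensors. This means $q\in\cQ_1$.

\emph{Stage 2.} For $q\in\cQ_1$ the amplitude is a nonzero multiple of $V_2\cdot M\xi_2$, where $V_2\perp\xi_2$ is arbitrary. The possible $\xi_2$ form a surface whose normal at the backscattering pair is parallel to $\xi_2$. So their directions fill an open set. All of them are eigenvectors of $M$, and thus $M$ is a multiple of $I$.

\emph{Stage 3.} For $q=(0,I\otimes I)$ the amplitude is $-(V_1\cdot\xi_1)(V_2\cdot\xi_2)\ne0$.
\end{proof}

The conditions in the lemma are linear with real coefficients, so it also holds for complex $q$. Let $\mathsf P_p$ be the orthogonal projection onto $\cQ_{p-1}\ominus\cQ_p$, and put $\nu_p=\tr(\mathsf P_p\nu)$. If $c_1,c_2$ are the two speeds used at stage $p$, set
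\[
|\eta|_p=\frac{|\eta|}{c_1(x)^{-1}+c_2(x)^{-1}} .
\]

\begin{lemma}\label{l:doubling}
Let $\m_0$ be non-trapping. There are $\kappa\in(0,1)$ and $C_\sharp$, depending only on $\m_0$, with the following property. For every $N$-sequence such that $\nu_{p'}=0$ for all $p'<p$,
\begin{equation}\label{doubling}
\nu_p(\{|\eta|_p\le R\})\le C_\sharp\,\nu_p(\{|\eta|_p\le\kappa R\})\qquad\text{for all }R>0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x_0\in\Ob$ and $\eta_0$ with $|\eta_0|_p=1$, and follow the trajectories of the backscattering pair. Along them $c_i|\xi_i|=1$. The intervals $I_i$ are compact, since otherwise the limit set of a trajectory would contain a trapped ray. Wherever the rays meet, their velocities differ. For different modes this holds because $c_P\ne c_S$. For equal modes it holds because the Hamilton flow is injective. So Proposition \ref{p:ghost} applies.

At a meeting time $t_l\ne0$, the triangle inequality gives
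\[
|\xi_2(t_l)-\xi_1(t_l)|_p\le1 ,
\]
with equality only if the two rays arrive in opposite directions. They also left $x_0$ in opposite directions, so in that case they form a closed curve in $\Ob$ with continuous tangent. For equal modes this is a closed ray, and for different modes it is a curve excluded by Definition \ref{def:nt}(ii). Thus the inequality is strict. We may therefore choose the cutoffs so that, for $l\ge1$, the symbol $n_{a^l}$ is supported in $\{|\eta|_p\le\kappa_0\}$ with $\kappa_0<1$.

By hypothesis and positivity, the values of $\nu$ are supported on $\cQ_{p-1}\otimes\CC$. By Lemma \ref{l:algebra}, all the nonnegative matrices $n_{a^l}$ annihilate $\cQ_p$, and $n_{a^0}$ is positive definite on $\cQ_{p-1}\ominus\cQ_p$ near $(x_0,\eta_0)$. Hence \eqref{ghost} bounds the $\nu_p$-measure of a neighbourhood of $(x_0,\eta_0)$ by a constant times $\nu_p(\{|\eta|_p\le\kappa_0\})$. The neighbourhood and the constant do not depend on $N$ or on the sequence.

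Finitely many such neighbourhoods cover $\{x\in\Ob,\ \kappa\le|\eta|_p\le1\}$ when $\kappa$ is close to one. This proves \eqref{doubling} for $R=1$. For general $R$, apply this case to the sequence with $h$ replaced by $h/R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $\cM=\{\m_0\}$. Choose $N\ge2m+1$ with $C_\sharp\kappa^{2N}<1$. If the theorem fails with $s=N+1$, then Theorem \ref{thm:lin} and Lemma \ref{l:seq} give an $N$-sequence satisfying \eqref{growth}. Iterating \eqref{doubling} $l$ times and using \eqref{growth}, we get
\[
\nu_1(\{|\eta|_1\le R\})\le\mathrm{const}\cdot(C_\sharp\kappa^{2N})^lR^{2N}\to0\qquad\text{as }l\to\infty .
\]
So $\nu_1=0$. The same argument then gives $\nu_2=0$ and $\nu_3=0$. Thus $\tr\nu=0$, contradicting \eqref{growth}.

For general $\cM$, suppose there are counterexamples with $s=k=T=C_0=j$ and $\epsilon=1/j$. Along a subsequence, $\m_1$ and $\m_2$ converge in $C^\infty$ to elements of $\cM$. Since $\|\Lambda_1-\Lambda_2\|_{m,j}\to0$, the two limits have the same Dirichlet-to-Neumann map for all times. Two smooth isotropic media with this property are equal \cite[Theorem 1.2]{DDDZ}. For large $j$, the counterexamples then contradict the case already proved, applied at the common limit.
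\end{proof}

\begin{rem}
The result of \cite{DDDZ} is used only in the last paragraph. If $\m_1$ and $\m_2$ are both isotropic, stage 2 is unnecessary, because the isotropic elements of $\cQ_1$ lie in $\cQ_2$. In that case condition (ii) of Definition \ref{def:nt} can be dropped.
\end{rem}

\section{Extension to strong anisotropy and proof of Theorem \ref{thm:hom}}\label{s:hom}

Let $\m_0=(\rho,C)$ be homogeneous. Rays are straight lines, so there are no artifacts, and we only need a substitute for Lemma \ref{l:algebra}. Call $\xi$ \emph{regular} if $G(\xi)$ has the largest number of distinct eigenvalues that occurs for $\m_0$. The other vectors form a proper algebraic cone, and near a regular vector every eigenvalue defines a mode. Call an $\eta$-pair \emph{regular} if both wave vectors are regular and the two group velocities differ.

\begin{lemma}\label{l:stroh}
Let $\eta\ne0$ and $q\in\cQ\otimes\CC$. If the amplitudes \eqref{amp} vanish for all modes, all regular $\eta$-pairs and all polarizations, then $q=0$.
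\end{lemma}

\begin{proof}
We may take $q$ real, and we denote by a dot the derivative in the direction $q$. We use the Stroh formalism \cite{Tanuma}. Let $n=\eta/|\eta|$. For $e\perp n$ define matrices $\mathsf T,\mathsf R,\mathsf J$ by
\[
W\cdot\mathsf TV=C(W\odot n,V\odot n),\quad W\cdot\mathsf RV=C(W\odot n,V\odot e),\quad W\cdot\mathsf JV=C(W\odot e,V\odot e).
\]
Then $\rho\,G(e+kn)=k^2\mathsf T+k(\mathsf R+\mathsf R^T)+\mathsf J$. Put $\mathsf F=-\mathsf T^{-1}\mathsf R$, $\mathsf K=\mathsf R^T\mathsf T^{-1}\mathsf R-\mathsf J$, and
\[
\mathsf N=\begin{pmatrix}\mathsf F&\mathsf T^{-1}\\ \rho\omega^2I+\mathsf K&\mathsf F^T\end{pmatrix},\qquad \mathsf I=\begin{pmatrix}0&I\\ I&0\end{pmatrix}.
\]
The eigenvectors of $\mathsf N$ with eigenvalue $k$ are the vectors $y=(V,k\mathsf TV+\mathsf RV)$ with $G(e+kn)V=\omega^2V$. For every stiffness tensor we have $\mathsf Rn=\mathsf Te$ and $\mathsf Jn=\mathsf R^Te$. Consequently
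\begin{equation}\label{rigid}
\mathsf Fn=-e,\qquad \mathsf Kn=0,\qquad \dot{\mathsf F}n=\dot{\mathsf K}n=0 .
\end{equation}

We first show that $\dot{\mathsf N}$ commutes with $\mathsf N$. The symmetric matrix $\mathsf I\mathsf N$ has the quadratic form
\[
(V,\tau)\mapsto\rho\omega^2|V|^2-V\cdot\mathsf JV+(\tau-\mathsf RV)\cdot\mathsf T^{-1}(\tau-\mathsf RV).
\]
Differentiating it shows that, for eigenvectors $y_1,y_2$, the number $y_2\cdot\mathsf I\dot{\mathsf N}y_1$ is the amplitude \eqref{amp} with $\xi_i=e+k_in$. For $|e|\ll\omega$ the form is positive definite. Then $\mathsf N$ is diagonalizable with real eigenvalues, and its eigenspaces are mutually $\mathsf I$-orthogonal.

For fixed $\omega$ and almost every such $e$, all the vectors $e+k_in$ are regular, since the irregular part of the slowness surface has dimension at most one. If $k_1\ne k_2$, the group velocities differ. Indeed, a common velocity $v$ would satisfy $v\cdot\xi_1=v\cdot\xi_2=\omega$, hence $v\cdot n=0$ and $v\cdot e=\omega$, which is impossible for $|e|\ll\omega$. After scaling and possibly exchanging the two vectors, we have a regular $\eta$-pair. So $y_2\cdot\mathsf I\dot{\mathsf N}y_1=0$ when $k_1\ne k_2$, and $\dot{\mathsf N}$ preserves each eigenspace. Thus $[\dot{\mathsf N},\mathsf N]=0$. This is a polynomial identity, so it holds for all $e\perp n$ and all $\omega$.

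Put $a=\dot\rho/\rho$. The coefficient of $\omega^2$ in the upper left block of the commutator shows that the derivative of $\mathsf T^{-1}$ is $a\mathsf T^{-1}$. Hence, by \eqref{rigid},
\[
\dot{\mathsf N}-a\mathsf N=\begin{pmatrix}X&0\\ Y&X^T\end{pmatrix},\qquad Xn=ae,\quad Yn=0,
\]
where $X,Y$ are independent of $\omega$ and $X$ is linear in $e$. This matrix also commutes with $\mathsf N$. The coefficient of $\omega^2$ in the lower left block gives $X=X^T$. By the description of the eigenvectors, $X$ preserves every eigenspace of $G(e+kn)$, for every real $k$. So $X$ commutes with $\mathsf T$, $\mathsf R+\mathsf R^T$ and $\mathsf J$. The upper left block now gives $Y=\mathsf RX-X\mathsf R$, and $Yn=0$ becomes
\begin{equation}\label{Xe}
a\,\mathsf Re=X\mathsf Te .
\end{equation}

Suppose $a\ne0$. Scale $q$ so that $a=1$, and fix $e\ne0$. Pairing \eqref{Xe} with $n$ gives $n\cdot\mathsf Re=e\cdot\mathsf Te$. Write $n=\sum n_l$, where $Xn_l=k_ln_l$ with distinct $k_l$, so that $e=\sum k_ln_l$. The commutation relations give
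\begin{align*}
\rho\sum_ln_l\cdot G(e-k_ln)n_l&=n\cdot\mathsf Jn-e\cdot(\mathsf R+\mathsf R^T)n+e\cdot\mathsf Te\\
&=e\cdot\mathsf Te-n\cdot\mathsf Re=0 .
\end{align*}
This contradicts the positivity of $G$. Hence $a=0$.

Now $Xn=0$, and \eqref{Xe} gives $X(e)e=0$. The form $W\cdot X(e)V$ on $n^\perp$ is symmetric in $(W,V)$ and skew in $(V,e)$, so $X=0$ by \eqref{braid}. Then $Y=0$ and $\dot{\mathsf N}=0$. It follows that $\dot\rho$, $\dot{\mathsf T}$, $\dot{\mathsf R}$ and $\dot{\mathsf J}$ all vanish, and so $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
We first check that \eqref{linzero} implies $q=0$. For an $\eta$-pair with frequency $\omega$, the functions $u=V_1e^{-\xi_1\cdot x}$ and $v=V_2e^{\xi_2\cdot x}$ solve $Lu=\omega^2\rho u$. With these solutions, \eqref{linzero} says that the amplitudes of $\langle q,e^{\eta\cdot x}\rangle\in\cQ$ vanish. By Lemma \ref{l:stroh}, the Laplace transform of $q$ vanishes at all real $\eta\ne0$. Hence $q=0$.

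If the theorem fails, Lemma \ref{l:seq} gives an $N$-sequence with $N=2m+1$ satisfying \eqref{growth}. Fix $x_0\in\Ob$ and $\eta_0\ne0$. The rays of a regular $\eta_0$-pair meet only at $t=0$, so Proposition \ref{p:ghost} gives $\cI(a^0)=0$. By Lemma \ref{l:stroh} and \eqref{nsym}, a finite sum of the corresponding symbols $n_{a^0}$ is positive definite at $(x_0,\eta_0)$. Hence $\nu$ vanishes near that point. By \eqref{growth}, $\nu$ also has no mass on $\{\eta=0\}$. So $\nu=0$, which is a contradiction.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{l:cgo} and \ref{l:tube}}\label{app}

\begin{proof}[Proof of Lemma \ref{l:cgo}]
Let $B'$ be any ball and $Z\in C_c^\infty(B')$. Put $\varphi=\tau x_1+\kappa x_1^2/2$ and $w=e^\varphi Z$. Then $e^\varphi\Delta Z=Sw+S'w$, where $S=\Delta+\varphi'^2$ is symmetric and $S'=-2\varphi'\p_1-\kappa$ is skew. Computing their commutator gives
\[
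\|e^\varphi\Delta Z\|^2=\|Sw\|^2+\|S'w\|^2+4\kappa\|\p_1w\|^2+4\kappa\|\varphi'w\|^2 .
\]
Also $\|\nabla w\|^2=\|\varphi'w\|^2-(Sw,w)$. When $\tau$ is large in terms of $\kappa$, the left side therefore dominates an absolute constant times $\kappa(\tau^2\|e^\varphi Z\|^2+\|e^\varphi\nabla Z\|^2)$. Fix $\kappa$ large enough to absorb the lower order terms of $\cP$. After a rotation, we obtain for every real $e\ne0$ and large $\tau$ the Carleman estimate
\[
\tau\|e^{\tau e\cdot x}Z\|\le\mathrm{const}\cdot\|e^{\tau e\cdot x}\cP Z\| .
\]
Together with elliptic regularity, this proves injectivity. The same estimate for $\cP^T$ and the Hahn--Banach theorem solve $\cP Z=F$ in $B'$ with $\|e^{-\tau e\cdot x}Z\|\le\mathrm{const}\cdot\|e^{-\tau e\cdot x}F\|$. Taking $B'\supset\overline B$ and using interior regularity proves (a).

For (b), put $a_0=a$ and solve
\[
(2\theta\cdot\nabla+A(\theta))a_{l+1}=-\cP a_l
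\]
successively near $\overline B$, using $\Phi$ and the Cauchy transform. Then $e^{\tau\theta\cdot x}\sum_{l\le M'}\tau^{-l}a_l$ solves the equation with error $e^{\tau\theta\cdot x}O(\tau^{-M'})$. Remove the error by the weighted solvability just proved, with $e=\operatorname{Re}\theta$. Interior estimates in $C^M$ lose a power of $\tau$ that depends only on $M$, so it suffices to take $M'$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tube}]
We may assume that $t\ge0$ and that $h$ is small. The flow is uniformly bi-Lipschitz, so $\Phi_{-t}(\supp b)$ is at a uniformly positive distance from $\supp a$. Choose a real $\varphi_0$, uniformly bounded in $S(1)$, equal to $0$ on $\supp a$ and to $-1$ on $\Phi_{-t}(\supp b)$. Put
\[
\varphi(t')=\varphi_0\circ\Phi_{-t'}+\frac{t'}{2T_0},\qquad H=\omega I+H' .
\]
Then $\varphi(t)\le-\frac12$ on $\supp b$. If $\epsilon_0$ is small, the Hermitian symbol
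\[
\Theta=\p_{t'}\varphi+\{H,\varphi\}=\frac1{2T_0}+\{H',\varphi\}
\]
is at least $1/(4T_0)$. Hence $\Op(\Theta)\ge0$ for small $h$.

Let $f(s)=e^{1/s}$ for $s<0$ and $f(s)=0$ for $s\ge0$. Then $(f^2)'=-g^2$ with $g$ smooth. Fix $0<r_0<r_1<\dots<\frac14$, and put $f_l=f(\varphi+r_l)$ and $g_l=g(\varphi+r_l)$. For $\|w_0\|\le1$ let $w(t')=e^{-it'\Op(H)/h}\Op(a)w_0$ and $\mathcal E_l=\|\Op(f_l)w\|^2$. Since $f_l$ is scalar, the symbol calculus gives
\[
\frac{d\mathcal E_l}{dt'}=-\big(\Op(\Theta)\Op(g_l)w,\Op(g_l)w\big)+h\big(\Op(e_l)w,w\big)+O(h^\infty),
\]
where $e_l$ is bounded in $S(1)$ and supported in $\{\varphi\le-r_l\}$. On that set $f_{l-1}$ is bounded below. So
\[
\frac{d\mathcal E_l}{dt'}\le C_lh\,\mathcal E_{l-1}+O(h^\infty).
\]
The initial values $\mathcal E_l(0)$ are negligible and $\mathcal E_0$ is bounded. By induction, $\mathcal E_l=O(h^l)$ on $[0,t]$. Finally $f_l(t)$ is bounded below on $\supp b$, so $\|\Op(b)w(t)\|=O(h^{l/2})$ for every $l$. All constants depend only on $r$, $T_0$ and the bounds on the symbols.
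\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AITY} D.~D. Ang, M. Ikehata, D.~D. Trong and M. Yamamoto, Unique continuation for a stationary isotropic Lam\'e system with variable coefficients, \emph{Comm. Partial Differential Equations} 23 (1998).
\bibitem{BZ} G. Bao and H. Zhang, Sensitivity analysis of an inverse problem for the wave equation with caustics, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{Beylkin} G. Beylkin, Imaging of discontinuities in the inverse scattering problem by inversion of a causal generalized Radon transform, \emph{J. Math. Phys.} 26 (1985).
\bibitem{BHKU1} S. Bhattacharyya, M.~V. de Hoop, V. Katsnelson and G. Uhlmann, Recovery of wave speeds and density of mass across a heterogeneous smooth interface from acoustic and elastic wave reflection operators, arXiv preprint, January 2022.
\bibitem{BHKU2} S. Bhattacharyya, M.~V. de Hoop, V. Katsnelson and G. Uhlmann, Recovery of piecewise smooth density and Lam\'e parameters from high-frequency exterior Cauchy data, arXiv:2203.08735.
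\bibitem{CNO} C.~I. C\^arstea, G. Nakamura and L. Oksanen, Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain, arXiv:1903.01178.
\bibitem{HNZ} M.~V. de Hoop, G. Nakamura and J. Zhai, Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map, arXiv:1803.01091.
\bibitem{DDDZ} H. Diao, Y. Dong, U. Durdiev and W. Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.
\bibitem{DD} H. Diao and U. Durdiev, Unique determination of the Lam\'e parameters in three dimensions, arXiv:2610.14741.
\bibitem{DDstab} H. Diao and U. Durdiev, Logarithmic stability for the inverse boundary problem in three-dimensional isotropic elasticity, arXiv:2610.24053.
\bibitem{EW} C. Emmrich and A. Weinstein, Geometry of the transport equation in multicomponent WKB approximations, \emph{Comm. Math. Phys.} 176 (1996).
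\bibitem{Eskin} G. Eskin, Global uniqueness in the inverse scattering problem for the Schr\"odinger operator with external Yang--Mills potentials, \emph{Comm. Math. Phys.} 222 (2001).
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{ISSW} J. Ilmavirta, M. Salo, H. Schl\"uter and D. Windisch, Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map, arXiv:2611.04856.
\bibitem{Ivrii} V. Ivrii, \emph{Microlocal Analysis and Precise Spectral Asymptotics}, Springer, 1998.
\bibitem{LMOSZ} M. Lassas, S. Ma, L. Oksanen, M. Salo and J. Zhai, Determination of an anisotropic perturbation in elastic inverse scattering, arXiv:2604.27390.
\bibitem{NU} G. Nakamura and G. Uhlmann, Complex geometrical optics solutions and pseudoanalytic matrices, in \emph{Ill-Posed and Inverse Problems}, VSP, 2002.
\bibitem{NS} G. Nenciu and V. Sordoni, Semiclassical limit for multistate Klein--Gordon systems: almost invariant subspaces, and scattering theory, \emph{J. Math. Phys.} 45 (2004).
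\bibitem{NolanSymes} C.~J. Nolan and W.~W. Symes, Global solution of a linearized inverse problem for the wave equation, \emph{Comm. Partial Differential Equations} 22 (1997).
\bibitem{OpenAI} OpenAI, Global uniqueness for the smooth isotropic elasticity inverse problem, preprint, September 2026, github.com/openai/math.
\bibitem{Rach1} L. Rachele, An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior, \emph{J. Differential Equations} 162 (2000).
\bibitem{Rach2} L. Rachele, Uniqueness of the density in an inverse problem for isotropic elastodynamics, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\bibitem{SU05} P. Stefanov and G. Uhlmann, Stable determination of generic simple metrics from the hyperbolic Dirichlet-to-Neumann map, \emph{Int. Math. Res. Not.} (2005).
\bibitem{SU09} P. Stefanov and G. Uhlmann, Linearizing non-linear inverse problems and an application to inverse backscattering, \emph{J. Funct. Anal.} 256 (2009).
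\bibitem{SUV16} P. Stefanov, G. Uhlmann and A. Vasy, On the stable recovery of a metric from the hyperbolic DN map with incomplete data, arXiv:1505.02853.
\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, The transmission problem in linear isotropic elasticity, \emph{Pure Appl. Anal.} 3 (2021).
\bibitem{Stolk} C.~C. Stolk, Microlocal analysis of a seismic linearized inverse problem, \emph{Wave Motion} 32 (2000).
\bibitem{SdH} C.~C. Stolk and M.~V. de Hoop, Microlocal analysis of seismic inverse scattering in anisotropic elastic media, \emph{Comm. Pure Appl. Math.} 55 (2002).
\bibitem{Tanuma} K. Tanuma, Stroh formalism and Rayleigh waves, \emph{J. Elasticity} 89 (2007).
\bibitem{Thomsen} L. Thomsen, Weak elastic anisotropy, \emph{Geophysics} 51 (1986).
\bibitem{Zworski} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
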